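\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Kb}{\overline K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fk}{\mathfrak k}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\divv}{\mathrm{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title[A sharp Buium--Coleman bound]{A sharp Buium--Coleman bound for subgroups of finite $p$-adic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g>1$ with good reduction over $\Q_p^{\mathrm{nr}}$, and let $\Gamma<J(\overline\Q_p)$ be a subgroup whose logarithms span a $\Q_p$-vector space of dimension $r$. For $p\geq 2g-1$ we show that $X\cap\Gamma$ meets at most $8(g-1)p^{4+(r+3)/(g-1)}$ residue discs, and that the growth rate $p^{r/(g-1)}$ is attained on every curve. Nothing is assumed about the ramification of $\Gamma$. We prove similar bounds at all primes, and we bound $X\cap\Gamma$ itself under Chabauty's condition.
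\end{abstract}
\maketitle

\section{Introduction}
Fix a prime $p$, and write $K=\Q_p^{\mathrm{nr}}$, with ring of integers $R$ and residue field $k$. Let $X/R$ be a smooth proper curve with geometrically connected fibres of genus $g>1$, embedded in its Jacobian $J$ by means of a point $b\in X(K)$. Let $\log_J:J(\Kb)\to\Lie J\otimes\Kb$ be the logarithm. The \emph{$p$-adic rank} of a subgroup $\Gamma<J(\Kb)$ is the dimension $r$ of the $\Q_p$-span of $\log_J\Gamma$. We write $r_0$ for the dimension of its $\Kb$-span, so that
\[
r_0\leq r\leq\dim_\Q\Gamma\otimes\Q .
\]
The last dimension may be infinite while $r$ is finite, as happens for the closure of an infinite finitely generated group. We write $J(K)_\divv$ for the group of points having a nonzero multiple in $J(K)$. Put
\[
s=\left\lceil\frac{2g-1}{\max(p,3)}\right\rceil,\qquad h=g-s .
\]
Thus $h=g-1$ if $p\geq2g-1$, and $h\geq(g-1)/3$ for all $p$. Our main result is the following.

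\begin{theorem}\label{thm:main}
Let $\Gamma<J(\Kb)$ have finite $p$-adic rank $r$. Put $m=\lfloor(r+g)/h\rfloor$ and $n=\lfloor(r+3g)/h\rfloor$.
\begin{enumerate}
\item If $p$ is odd, then
\[
\#\red(X(K)\cap\Gamma)\leq(2g-2)(p+p^2+\dots+p^{m+1}),
\]
where $\red:X(\Kb)\to X(k)$ is reduction.
\item For every $p$,
\[
\#\red(X(\Kb)\cap\Gamma)\leq8(g-1)p^{n+1}.
\]
\item Suppose that $r_0<g$. Then for every $p$,
\[
\#(X(\Kb)\cap\Gamma)\leq9N\log_pN,\qquad N=4(g-1)p^{2n+1}.
\]
If moreover $p\geq5$ and $\Gamma\subset J(K)_\divv$, then
\[
\#(X(\Kb)\cap\Gamma)\leq(2g-2)(p+p^2+\dots+p^{m+1})+2r_0+\left\lfloor\frac{2r_0}{p-2}\right\rfloor .
\]
\end{enumerate}
\end{theorem}

Here $\log_p$ is the real logarithm to base $p$. For $p\geq2g-1$, the bounds in (1) and (2) and the second bound in (3) grow like $p^{r/(g-1)}$. There is no curve for which this can be improved.

\begin{theorem}\label{thm:sharp}
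Let $p$ be odd. There is a constant $c=c(X,b)>0$ such that, for every $r\geq0$, some $\Gamma<J(K)$ of $p$-adic rank at most $r$ and with $r_0<g$ satisfies $\#\red(X(K)\cap\Gamma)\geq c\,p^{r/(g-1)}$.
\end{theorem}

For fixed $p$ and $r=O(g)$, the same three bounds are linear in $g$. This order is also optimal, as the Weierstrass points of hyperelliptic curves show for odd $p$. At the cost of a larger bound, the curve may be ramified too.

\begin{theorem}\label{thm:base}
Let $X/\Kb$ be any curve of genus $g>1$ with good reduction, embedded in $J$ by any base point. If $\Gamma<J(\Kb)$ has $p$-adic rank $r$, then $\#\red(X(\Kb)\cap\Gamma)\leq4(g-1)p^{r+4g+1}$.
\end{theorem}

Over number fields, Theorem \ref{thm:main} has the following consequence.

\begin{corollary}\label{cor}
Let $X$ be a curve of genus $g>1$ over a number field $F$, embedded in $J$ by a rational point, and let $r$ be the rank of $J(F)$. Suppose that $X$ has good reduction at an unramified prime above $p$. Then $\#(X(\overline F)\cap J(F)_\divv)$ is at most $(2g-2)(p^2+p)+2r$ if $p\geq2g$ and $r\leq g-3$, and at most $1563(g-1)$ if $p=5$ and $r<g$.
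\end{corollary}

Theorem \ref{thm:main} strengthens the bounds of Dogra and Pandit \cite[Theorem 1]{DP25}, which build on work of Raynaud \cite{Ray}, Coleman \cite{Col85,Col87} and Buium \cite{Bui96}. For $\dim_\Q\Gamma\otimes\Q=r$, they bound the set in part (1) by
\[
p^{3g+r}3^g[p(2g-2)+6g]\,g!.
\]
They bound $X(\Kb)\cap\Gamma$ by this number plus $2r$ when $p\geq2g$, $r<g$ and $\Gamma\subset J(K)_\divv$. To do so they show that $X(\Kb)\cap J(K)_\divv\subset X(K)$ for $p\geq2g$. Minamide \cite{Min} has since proved this inclusion for $p\geq5$, and we use his theorem for the second bound in part (3) only. A bound for the reductions of ramified points in the Zilber--Pink problem is given in \cite{DP26}.

For groups of finite rank, uniform bounds were obtained from height inequalities by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh}. Yu, Yuan and Zhou \cite[Theorem 1.2]{YYZ} proved the explicit estimate
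\[
\#(X(\Kb)\cap\Gamma)\leq10^{13}g^8\min\Big\{1+\frac5{4\sqrt g},\,1+\frac{3\log g}g\Big\}^{\dim_\Q\Gamma\otimes\Q}.
\]
It needs neither good reduction nor Chabauty's condition, and we do not recover it. On the other hand, part (3) is stronger when $r<g$ and $p$ is small compared with $g$, and the height method does not apply to $p$-adic closures. Indeed, Theorem \ref{thm:sharp} shows that the displayed estimate fails for large $p$ if the rank is replaced by the $p$-adic rank.

Our optimality statement concerns the dependence on the $p$-adic rank. For odd $p<2g-1$ we show only that the best coefficient of $r$ in the exponent lies between $1/(g-1)$ and $1/h$. We do not claim that Theorem \ref{thm:base} or the first bound in part (3) is sharp.

There are two main ideas. First, we do not split $\Gamma$ into cosets of $p\Gamma$. We construct many additive characters of Buium's jet space which vanish on all of $\Gamma$, by a dimension count like that of \cite{Bui95}. We then eliminate the jet coordinate \emph{linearly}, by a determinant in the spirit of St\"ohr and Voloch \cite{SV}. Second, we sort ramified points $x$ by the value $dx$ of Fontaine's integral \cite{Fon}. If $dx=0$, then $x$ still defines a point of the jet space. If $dx\neq0$, then $dx$ is a tangent vector to $X$ lying in a group with few generators, and a second determinant applies.

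\section{Proof of part (1): the Buium step}\label{sec:buium}
It suffices to prove each upper bound for a finite subset $\Sigma$ of the intersection in question. Such a set is defined over a finite extension of $\Q_p$. The closure $G$ of the group it generates is therefore the product of a finite group and $\Z_p^{r'}$, with $r'\leq r$. Hence every subgroup $G'<G$ of finite index satisfies
\begin{equation}\label{eq:gens}
\dim_{\F_p}G'/pG'\leq r+\dim_{\F_p}G'[p]\leq r+2g .
\end{equation}
We keep the notation $\Sigma$ and $G$ throughout. The number $s$ enters through the following lemma.

\begin{lemma}\label{lem:D}
Every nonempty open subset of $X_k$ contains a reduced divisor $D$ of degree $s$ with $H^0(X_k,\Omega(-pD))=0$.
\end{lemma}
\begin{proof}
For odd $p$ we have $ps>2g-2$, so any $D$ will do. Let $p=2$. By semicontinuity, it is enough to find one effective divisor of degree at most $s$ with the vanishing property.

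Let $j$ be maximal such that $h^0(\Omega(-2D))=g-2j$ for some effective $D$ of degree $j$. Adding $g-2j$ general points to $D$ gives a divisor of degree $g-j$ with the vanishing property. So it suffices to show that $3j\geq g-1$, which is clear if $g-2j\leq1$.

Otherwise, by maximality, no divisor $2P$ imposes two conditions on $H^0(\Omega(-2D))$. The ratio of any section to a fixed nonzero section $\omega$ then has zero differential, so it is a square. The square roots are sections of the special divisor $\lfloor\frac12\operatorname{div}\omega\rfloor-D$, of degree at most $g-1-j$. Clifford's theorem gives $2(g-2j-1)\leq g-1-j$, as required.
\end{proof}

\subsection{Characters of the jet space}
Let $W_2$ denote Witt vectors of length two. For $Y/R$ smooth, the first jet space $Y^1$ is the smooth $k$-scheme with $Y^1(C)=Y(W_2(C))$ for $k$-algebras $C$; see \cite{Bui96}. It depends only on $Y$ modulo $p^2$, and $Y^1(k)=Y(R/p^2)$.

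A function $z$ on $Y$ gives a pair of functions $(z,z')$ on $Y^1$. By a \emph{chart} we mean an affine open $U\subset X$, meeting $X_k$, with an \'etale coordinate $t$. Then $U^1=U_k\times\mathbb A^1$ with coordinate $t'$. Since $(c,c')(0,u)=(0,c^pu)$ in $W_2(C)$, Taylor's formula gives
\begin{equation}\label{eq:change}
z'=(dz/dt)^p\,t'+\beta_z,\qquad\beta_z\in\cO(U_k),
\end{equation}
for $z\in\cO(U)$.

Fix a basis $\eta_1,\dots,\eta_g$ of $H^0(X,\Omega)=H^0(J,\Omega)$. It gives coordinates on $\Lie J$, in which $\partial/\partial t$ is the nowhere vanishing vector $\tau=(\eta_j/dt)_j$. The group $J^1$ is an extension of $J_k$ by $V=\Ga^g$. By \eqref{eq:change}, adding $u$ to $t'$ translates a point of $U^1\subset J^1$ by $u\tau^{(p)}\in V$, where $(p)$ means that the coordinates are raised to the $p$th power.

Let $\cA_\ell$ be the space of additive polynomials of degree at most $p^\ell$ on $V$. It has dimension $(\ell+1)g$. For $\psi\in\cA_\ell$ we have
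\[
\psi(u\tau^{(p)})=\sum_{i=0}^\ell A_i(\psi)u^{p^i},\qquad A_i(\psi)=(\omega_i/dt)^{p^{i+1}},
\]
where the differentials $\omega_i\in H^0(X_k,\Omega)$ determine $\psi$, and each $A_i$ is $k$-linear in $\psi$.

A \emph{character} is a homomorphism $J^1\to\Ga$. There is an exact sequence of $k$-vector spaces
\begin{equation}\label{eq:ext}
0\to\Hom(J^1,\Ga)\to\Hom(V,\Ga)\to\Ext(J_k,\Ga),
\end{equation}
and $\Ext(J_k,\Ga)\simeq H^1(J_k,\cO)$ has dimension $g$ \cite[Chapter VII]{Ser}. Hence the subspace $\cC_\ell\subset\cA_\ell$ of characters has dimension at least $\ell g$. The restriction of $\psi\in\cC_\ell$ to $U^1$ is
\begin{equation}\label{eq:psi}
\psi=f(\psi)+\sum_{i=0}^\ell A_i(\psi)\,t'^{\,p^i},\qquad f(\psi)\in\cO(U_k).
\end{equation}

\begin{lemma}\label{lem:dchi}
For every character $\chi$ there is an $\eta\in H^0(X_k,\Omega)$ such that
\[
df(\chi)=\eta+A_0(\chi)t^{p-1}dt .
\]
If $\eta=0$, then $\chi$ is the $p$th power of a character.
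\end{lemma}
\begin{proof}
The map $W_2(C)\to\Omega_{C/k}$ given by $(c,c')\mapsto c^{p-1}dc+dc'$ is a $W_2(k)$-derivation, where $(c,c')$ acts on $\Omega_{C/k}$ as $c^p$. It therefore attaches to each differential $\omega$ on $Y_k$ a differential $\omega'$ on $Y^1$, additively and functorially in $Y$. In particular the $\eta_j'$ are invariant differentials on $J^1$. On $U^1$ we have
\[
(a\,dt)'=a^p(t^{p-1}dt+dt').
\]
So the $2g$ forms $\eta_j,\eta_j'$ are linearly independent, and they form a basis of the invariant differentials of $J^1$.

Write $d\chi=\eta+\omega'$, with $\omega=a\,dt$ on $U_k$. Comparison with \eqref{eq:psi} gives $A_0(\chi)=a^p$ and the stated formula. If $\eta=0$, then $a^pt^{p-1}dt$ is exact, and applying the Cartier operator gives $\omega=0$. Thus $d\chi=0$ on $J^1$. So $\chi$ is the $p$th power of a regular function, which is again additive.
\end{proof}

\subsection{The determinant}
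Given a subspace $\Psi\subset\cC_\ell$, we regard $f$ and the $A_i$ as vectors in $\Psi^\vee\otimes k(X_k)$.

\begin{proposition}\label{prop:det}
Suppose that $\dim\Psi>(\ell+1)s$. Then $f$ is not in the span of $A_0,\dots,A_\ell$. The common zeros of $\Psi$ on $X^1$ lie over at most $(2g-2)(p+\dots+p^{\ell+1})$ points of $X_k$.
\end{proposition}
\begin{proof}
Suppose that $f=\sum u_iA_i$ with $u_i\in k(X_k)$. Choose $D\subset U_k$ as in Lemma \ref{lem:D}, avoiding the poles of the $u_i$. There is a nonzero $\psi\in\Psi$ such that every $A_i(\psi)$ vanishes on $D$, since this imposes $(\ell+1)s$ linear conditions. Being a $p^{i+1}$th power, $A_i(\psi)$ then vanishes on $p^{i+1}D$.

Write $\psi=\chi^{p^j}$ with $\chi$ a character and $j$ maximal. Then $A_i(\psi)=0$ for $i<j$, so $f(\psi)=\sum u_iA_i(\psi)$ vanishes on $p^{j+1}D$. Taking $p^j$th roots, we see that $f(\chi)$ and $A_0(\chi)$ vanish on $pD$. So does $df(\chi)$, because we are in characteristic $p$. The differential $\eta$ of Lemma \ref{lem:dchi} thus lies in $H^0(\Omega(-pD))=0$, contradicting the maximality of $j$.

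Now let $(A_i)_{i\in I}$ be a basis of the span of the $A_i$, and put $M=\sum_{i\in I}p^{i+1}$. By \eqref{eq:change}, a change of chart preserves $A_i\,dt^{\otimes p^{i+1}}$ and alters $f$ by a combination of the $A_i$. Hence
\[
\Delta=\Big(f\wedge\bigwedge_{i\in I}A_i\Big)dt^{\otimes M}
\]
is a nonzero vector of global sections of $\Omega^{\otimes M}$. Suppose that $\Psi$ has a common zero over $z\in X(k)$. By \eqref{eq:psi}, $f(z)$ lies in the span of $A_0(z),\dots,A_\ell(z)$, which has dimension at most $\#I$. So $\Delta(z)=0$, and there are at most $(2g-2)M$ such $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} part (1)]
Here $G\subset J(R)$ maps to $J^1(k)$, and $\Sigma$ maps into $X^1(k)$. Put $a=\dim G[p]$. As $p$ is odd, $G[p]$ injects into $J(k)$. Consider the linear map
\[
\Ext(J_k,\Ga)\to\Hom(G[p],k)
\]
sending an extension to $P\mapsto p\widetilde P$, where $\widetilde P$ is any lift to that extension of the reduction of $P$. It is surjective: push out $0\to J_k[p]\to J_k\to J_k\to0$ along homomorphisms from the \'etale quotient of $J_k[p]$ to $\Ga$. It kills every pushout of $J^1$, because the image of $P$ in $J^1(k)$ is a lift killed by $p$.

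So the last map of \eqref{eq:ext} has rank at most $g-a$, and $\dim\cC_m\geq mg+a$. By \eqref{eq:gens}, the characters in $\cC_m$ which vanish on $G$ form a space of dimension at least $mg-r$. This exceeds $(m+1)s$, since $(m+1)h>r+g$. Now apply Proposition \ref{prop:det}.
\end{proof}

\section{Proof of part (2): the Fontaine step}\label{sec:fontaine}
Choose a finite extension $L/K$, of even degree $e$, with $G\subset J(\cO_L)$. Let $\pi$ be a uniformiser with Eisenstein polynomial $E\in R[T]$. Put $\fo=k[[T]]$ and $\fk=k((T))$, and identify $\cO_L/p$ with $\fo/T^e$ by $\pi\mapsto T$. We normalise valuations by $v(\pi)=v(T)=1/e$. The valuation of a vector is the least valuation of its coordinates. For $x\in X(\cO_L)$, let $x^\flat\in X_k(\fo)$ be a lift of $x$ modulo $p$.

\subsection{Fontaine's integral}
The ring $S=R[T]/(E^2)$ is an extension of $\cO_L$ by the square-zero ideal $ES\simeq\cO_L$. Hence there is an exact sequence
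\[
0\to\Lie J\otimes\cO_L\to J(S)\to J(\cO_L)\to0 .
\]
Let $\partial:S\to L$ be the $R$-derivation with $\partial E=1$, that is, $\partial T=(dE/dT)(\pi)^{-1}$. Pulling back invariant differentials and contracting with $\partial$ gives a homomorphism $\partial:J(S)\to\Lie J\otimes L$, which is the identity on $\Lie J\otimes\cO_L$. It induces Fontaine's integral
\[
d:J(\cO_L)\to\Lie J\otimes L/\cO_L .
\]
Lifts $\tilde x\in U(S)$ of a point $x\in U(\cO_L)$ correspond to lifts of $t(x)$, and they satisfy
\begin{equation}\label{eq:tangent}
\partial\tilde x=\partial(t(\tilde x))\,\tau(x).
\end{equation}

For $\nu\geq0$, let $G_\nu$ be the group of $P\in G$ for which $dP$ has a representative of valuation at least $-\nu$. It has finite index in $G$, because a power of $p$ kills the image of $d$.

A point $P$ with $dP=0$ has a unique lift to $J(S)$ killed by $\partial$. By \eqref{eq:tangent}, this lift lies in $X(S)$ if $P$ lies on $X$. Composing with the map $S\to R/p^2$, $T\mapsto0$, we obtain a homomorphism
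\begin{equation}\label{eq:nabla}
G_0\to J^1(k)
\end{equation}
which lifts reduction and sends $\Sigma\cap G_0$ into $X^1(k)$. The lifting used here is a finite-level form of the known embedding of the kernel of the K\"ahler differential of $\cO_{\Kb}$ into $A_{\mathrm{inf}}/(\ker\theta)^2$; see \cite{Colm,IMZ}.

\subsection{Points with nonzero integral}
A \emph{form of weight $M$} will mean an element of $H^0(X_k,\Omega^{\otimes M})\otimes\fo$. We call a form, or a vector, \emph{primitive} if it is nonzero modulo $T$. The valuation of a form at a point is computed in any chart containing the point. Let $\cK$ be the function field of $X_k\otimes\fk$, with the valuation $v$ defined by the special fibre.

\begin{lemma}\label{lem:cone}
Let $\Psi$ be a direct summand of $\cA_\ell\otimes\fo$ of rank greater than $(\ell+1)s$. There is a primitive form $\Delta$ of weight at most $p+\dots+p^{\ell+1}$ with the following property. Let $\fk'$ be a valued extension of $\fk$, let $y$ be a point of a chart $U_k$ over its valuation ring, and let $u\in\fk'$ satisfy $v(u)<0$. If $\psi(u\tau(y)^{(p)})$ is integral for all $\psi\in\Psi$, then $v(\Delta(y))\geq-v(u)$.
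\end{lemma}
\begin{proof}
Regard the $A_i$ as vectors in $\Psi^\vee\otimes\cK$. We claim that for some $j$, no vector in $A_j+\sum_{i\neq j}\cK A_i$ has positive valuation.

Suppose not. For each $j$ choose $u_{ji}\in\cK$ with $u_{jj}=1$ and $v(\sum_iu_{ji}A_i)>0$. Take $D$ as in Lemma \ref{lem:D} such that each nonzero $u_{ji}$ is a power of $T$ times a function invertible along $D$. There is a primitive $\psi\in\Psi$ with $A_i(\psi)(z)=0$ for all $i$ and all $z\in D$. Choose $j$ with $A_j(\psi)$ primitive.

The sum $\sum_iu_{ji}A_i(\psi)$ has positive valuation and has a term of valuation zero. So its terms of least valuation cancel. This gives a nonempty relation
\[
\sum_{i\in I}\bar u_i\,(\omega_i/dt)^{p^{i+1}}=0
\]
in $k(X_k)$, in which the $\bar u_i$ are invertible along $D$ and $0\neq\omega_i\in H^0(\Omega(-D))$. For the least $i\in I$, the relation forces $\omega_i$ to vanish on $pD$. This is impossible, and the claim follows.

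Among the $A_i$ with $i\neq j$ choose a basis of their span. Let $B$ be its exterior product, divided by a power of $T$ so as to be primitive. By the claim, $A_j\wedge B$ is a primitive vector of forms. Let $\Delta$ be a primitive coordinate of it. Since $A_i\wedge B=0$ for $i\neq j$, the vector
\[
u^{p^j}(A_j\wedge B)(y)=\Big(\sum_iu^{p^i}A_i(y)\Big)\wedge B(y)
\]
is integral. Thus $v(\Delta(y))\geq-p^jv(u)\geq-v(u)$.
\end{proof}

\begin{proposition}\label{prop:large}
There is a primitive form $\Delta_\infty$ of weight at most $2(p+\dots+p^n)$ such that
\[
v(\Delta_\infty(x^\flat))\geq\min\{-v(dx),1/2\}
\]
for all $x\in\Sigma$ with $dx\neq0$.
\end{proposition}
\begin{proof}
Let $\nu\in\{1,3/2\}$. The module $\pi^{-\nu e}\cO_L/\pi^{(1-\nu)e}\cO_L$ is free of rank one over $\cO_L/p$; identify it with $T^{-e}\fo/\fo$. Then $P\mapsto(dP)^{(p)}$ defines a homomorphism $G_\nu\to V(\fk)/V(\fo)$. By \eqref{eq:gens}, its image is generated by the classes of $r+2g$ elements of $V(\fk)$. Their annihilator $\Psi$ in $\cA_{n-1}\otimes\fo$ is a direct summand of rank at least $ng-r-2g$. This exceeds $ns$, since $nh>r+3g-h$. Let $\Delta_\nu$ be the form given by Lemma \ref{lem:cone}, and put $\Delta_\infty=\Delta_1\Delta_{3/2}$.

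Given $x$, let $c=\min\{-v(dx),1/2\}$. For some $a\geq0$ and one of the two values of $\nu$, we have
\[
-\nu\leq v(p^a\,dx)\leq1-\nu-c .
\]
By \eqref{eq:tangent}, the image of $p^ax\in G_\nu$ is represented by $u\tau(x^\flat)^{(p)}$ with $v(u)\leq-pc$. Every $\psi\in\Psi$ is integral on this vector, so $v(\Delta_\nu(x^\flat))\geq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} part (2)]
By \eqref{eq:gens}, the characters in $\cC_n$ which vanish on the image of \eqref{eq:nabla} form a space of dimension at least
\begin{equation}\label{eq:n}
ng-r-2g>(n+1)s .
\end{equation}
So Proposition \ref{prop:det} applies to $\red(\Sigma\cap G_0)$. The other points of $\Sigma$ reduce to zeros of $\Delta_\infty$ modulo $T$. Hence
\[
\#\red\Sigma\leq(2g-2)\Big(\sum_{i=1}^{n+1}p^i+2\sum_{i=1}^np^i\Big)\leq8(g-1)p^{n+1}.\qedhere
\]
\end{proof}

\section{Proof of part (3): the Chabauty--Coleman step}
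An abelian integral can have infinitely many ramified zeros in one residue disc, so part (2) is not enough to bound $\Sigma$. We first confine $\Sigma$ to a region where a primitive form has valuation at least $1/2$. We then count the zeros of an integral in that region.

\subsection{Confining the points}
Write $\psi(y,u)$ for the value of \eqref{eq:psi} at a point $y$ and $t'=u$.

\begin{lemma}\label{lem:res}
Let $\Psi$ be a direct summand of $\cC_n\otimes\fo$ of rank greater than $(n+1)s$. There is a primitive form $\Delta$ of weight at most $p^{2n+1}$ with the following property. If $y\in U_k(\fo)$ and $u\in\fk$ satisfy $v(\psi(y,u))\geq1/2$ for all $\psi\in\Psi$, then $v(\Delta(y))\geq1/2$.
\end{lemma}
\begin{proof}
View each $\psi$ as a polynomial in $\cK[t']$, and extend $v$ to $\overline\cK$. No $u\in\overline\cK$ satisfies $v(\psi(u))>0$ for all $\psi\in\Psi$. For $v(u)\geq0$, this follows by reduction from the first assertion of Proposition \ref{prop:det}. For $v(u)<0$, it follows from Lemma \ref{lem:cone} applied to the generic point, where a primitive form has valuation zero.

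We next show that two elements of $\Psi$ already have this property. As $k$ is infinite, $\Psi$ is not a finite union of proper submodules. So we may choose $\psi_1$ minimising $v(A_i(\psi_1))$ for all $i$ at once. We may then choose $\psi_2$ with $v(\psi_2(\alpha))\leq0$ at every root $\alpha$ of $\psi_1$. Suppose that $v(\psi_1(u))>0$. By the Newton polygon of
\[
\psi_1(u+Z)=\psi_1(u)+\sum A_i(\psi_1)Z^{p^i},
\]
there is a root $\alpha=u+\beta$ of $\psi_1$ with $v(A_i(\psi_1)\beta^{p^i})>0$ for all $i$. Then $v(\psi_2(u)-\psi_2(\alpha))>0$ by the choice of $\psi_1$, and so $v(\psi_2(u))\leq0$.

Let $p^\ell\leq p^n$ be the degree of $\psi_1$. Let $\mathcal R(Z_1,Z_2)$ be the resultant of $\psi_1-Z_1$ and $\psi_2-Z_2$, both taken with formal degree $p^\ell$. By \eqref{eq:change}, its coefficients are forms of weight $p^{2\ell+1}$. We have shown that $\mathcal R$ has no zero in $\overline\cK{}^2$ with $v(Z_1),v(Z_2)>0$. Its constant coefficient therefore has the least valuation among its coefficients.

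Divide $\mathcal R$ by a power of $T$ so that this coefficient, $\Delta$, is primitive. All coefficients remain integral. The specialisation of $\mathcal R$ at $y$ vanishes at $(\psi_1(y,u),\psi_2(y,u))$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:confine}
There is a primitive form $\Delta$ of weight at most $2p^{2n+1}$ with $v(\Delta(x^\flat))\geq1/2$ for all $x\in\Sigma$.
\end{proposition}
\begin{proof}
The $R$-algebra map $R[T]\to W_2(\fo/T^e)$ with $T\mapsto(T,0)$ sends $E$ to $(0,\epsilon)$ for some $\epsilon\in\fo$. This element has square zero, so we obtain a homomorphism $w:J(S)\to J^1(\fo/T^e)$. It sends $\xi\in\Lie J\otimes\cO_L$ to $\epsilon\xi^{(p)}\in V(\fo/T^e)$.

Let $P\in G_{1/2}$ have lift $\widetilde P\in J(S)$. Identify $\pi^{-e/2}\cO_L/\pi^{e/2}\cO_L$ with $T^{-e/2}\fo/T^{e/2}\fo$ by $\pi\mapsto T$. Then $(\partial\widetilde P)^{(p)}\in V(\fk)$ is defined modulo $T^e$. For $\psi\in\cC_n\otimes\fo$ put
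\[
\psi^\sharp(P)=\psi(w\widetilde P)-\psi\big(\epsilon(\partial\widetilde P)^{(p)}\big)\in\fk/T^e\fo .
\]
The right side is additive in $\widetilde P$ and vanishes on $\Lie J\otimes\cO_L$. So $\psi^\sharp$ is a well-defined homomorphism on $G_{1/2}$.

For fixed $P$, the map $\psi\mapsto\psi^\sharp(P)$ lifts to an $\fo$-linear map to $\fk$. By \eqref{eq:gens} and \eqref{eq:n}, there is thus a direct summand $\Psi$ of rank greater than $(n+1)s$ on which $\psi^\sharp=0$. Let $\Delta_0$ be the form given by Lemma \ref{lem:res}.

Let $x\in\Sigma\cap G_{1/2}$, with lift $\tilde x\in U(S)$. Then $w\tilde x$ is the reduction of a point $(x^\flat,u_1)\in U^1(\fo)$. By \eqref{eq:tangent}, $\partial\tilde x$ is represented by $u_0\tau(x^\flat)$ for some $u_0\in\fk$. Hence
\[
\psi(x^\flat,u_1-\epsilon u_0^p)\equiv\psi^\sharp(x)=0\pmod{T^e}
\]
for all $\psi\in\Psi$, and so $v(\Delta_0(x^\flat))\geq1/2$. The remaining points of $\Sigma$ are covered by Proposition \ref{prop:large}. Take $\Delta=\Delta_0\Delta_\infty$.
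\end{proof}

\subsection{Counting zeros}
\begin{lemma}\label{lem:zeros}
Let $Q\in\mathbb C_p[t]$ be monic of degree $\mu\geq1$, with all roots in the open unit disc. Let $F\in\mathbb C_p[[t]]$ be such that $\dot F=dF/dt$ has integral coefficients, with first unit coefficient in degree $\kappa$. If $N\geq\max\{\mu,\kappa+1,64\}$, then $F$ has at most $\kappa+\mu+8\mu\log_pN$ zeros in the region $v(Q)\geq1/2$.
\end{lemma}
\begin{proof}
Let $\alpha$ run over the roots of $Q$, with multiplicity. For $c>0$, let $B_\alpha(c)=\{v(t-\alpha)\geq\lambda_\alpha(c)\}$ be the largest disc about $\alpha$ on which $v(Q)\geq c$. Thus
\[
\sum_{\alpha'}\min\{\lambda_\alpha(c),v(\alpha-\alpha')\}=c .
\]
In particular $\lambda_\alpha(1/4)\geq1/(4\mu)$ and $\lambda_\alpha(1/2)-\lambda_\alpha(1/4)\leq1/4$. For fixed $c$ these discs cover the region $v(Q)\geq c$, and any two are equal or disjoint.

Write $v_{\alpha,c}(H)$ for the least valuation of a function $H$ on $B_\alpha(c)$. Then $\sum_\alpha v_{\alpha,c}(t-\beta)=\min\{c,v(Q(\beta))\}$. Put $\theta_\alpha(H)=v_{\alpha,1/2}(H)-v_{\alpha,1/4}(H)\geq0$, and let $Z$ be the number of zeros to be bounded. Weierstrass preparation gives
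\begin{equation}\label{eq:jensen}
\sum_\alpha\theta_\alpha(F)\geq Z/4,\qquad\sum_\alpha\theta_\alpha(\dot F)\leq\kappa/4 .
\end{equation}

Fix $\alpha$, write $F=\sum b_i(t-\alpha)^i$, and put $\lambda=\lambda_\alpha(1/4)$. Let $j$ minimise $v(b_j)+j\lambda$. If $j=0$, then $\theta_\alpha(F)=0$. Suppose that $j\geq1$. Since $jb_j$ is integral and $(\kappa+1)b_{\kappa+1}$ is a unit,
\begin{equation}\label{eq:newton}
j\lambda-v(j)\leq(\kappa+1)\lambda .
\end{equation}
Hence $j\leq N(1+4\log_2j)$, which forces $j\leq N^2$ because $N\geq64$. Comparing coefficients gives
\[
v_{\alpha,1/4}(F)\geq v_{\alpha,1/4}(\dot F)+\lambda-v(j),\qquad v_{\alpha,1/2}(F)\leq v_{\alpha,1/2}(\dot F)+\lambda_\alpha(1/2).
\]
So in all cases $\theta_\alpha(F)\leq\theta_\alpha(\dot F)+1/4+2\log_pN$. Sum over $\alpha$ and use \eqref{eq:jensen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} part (3)]
As $r_0<g$, there is a differential $\omega\in H^0(X,\Omega)\otimes\cO_{\Kb}$, with nonzero reduction $\bar\omega$, such that $\int_b^x\omega=0$ on $\Sigma$. Let $\Delta$ be as in Proposition \ref{prop:confine}. For $z\in X(k)$, let $\kappa_z$ and $\mu_z$ be the orders at $z$ of $\bar\omega$ and of $\Delta$ modulo $T$. Then $\sum\kappa_z=2g-2$ and $\sum\mu_z\leq N$.

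Let $z\in\red\Sigma$, and let $t$ be a parameter over $R$ on its residue disc. In $(\cO_L/p)[[t]]$, the expansion of $\Delta$ is a unit times a distinguished polynomial of degree $\mu_z$. A monic lift $Q$ of this polynomial has valuation at least $1/2$ at the points of $\Sigma$ in the disc. Since $n\geq3$, we have $N\geq4p^7$. Lemma \ref{lem:zeros}, applied to $F=\int_b\omega$ on each such disc, gives
\[
\#\Sigma\leq2g-2+N+8N\log_pN\leq9N\log_pN .
\]

Now let $p\geq5$ and $\Gamma\subset J(K)_\divv$. The Main Theorem of \cite{Min} states that, for $p\geq5$ and $J$ of good reduction, a point $x\in X(\Kb)$ lies in $X(K)$ if $\sigma x-x$ is torsion for all $\sigma\in\mathrm{Gal}(\Kb/K)$. (It is stated over the completion of $K$, which has the same Galois group.) So $\Sigma\subset X(K)$, and part (1) bounds $\red\Sigma$.

We finish with the argument of Coleman \cite{Col85} and Stoll \cite{Sto}. The differentials over $R$ which annihilate $\log_J\Gamma$ reduce to a space of dimension $g-r_0$. Let $\kappa_z$ now be the least order at $z$ of an element of this space. Clifford's theorem gives $\sum\kappa_z\leq2r_0$.

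For $z\in\red\Sigma$, choose $\omega$ attaining $\kappa_z$, and let $j\geq1$ be the number of zeros of $\int_b\omega$ with $v(t)\geq1$. As in \eqref{eq:newton}, $j-v(j)\leq\kappa_z+1$. Since $j\geq1+(p-1)v(j)$, we get $j\leq1+\kappa_z+\lfloor\kappa_z/(p-2)\rfloor$. Summing over $z$ gives the second bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply the second bound of part (3). In the first case $m=1$ and $2r_0<p-2$. In the second case $2g-1<4h$, so $m\leq3$, and the bound is at most $(1560+8/3)(g-1)$.
\end{proof}

\section{The exponent is optimal}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose $q_0$ such that $X$, $b$ and a differential $\omega$ with $\bar\omega\neq0$ are defined over $W(\F_{q_0})$. Frobenius acts on $J(k)[p^\infty]$ through an element of $\mathrm{GL}_\gamma(\Z_p)$, where $\gamma$ is the $p$-rank. For $j\equiv1$ modulo $p\cdot\#\mathrm{GL}_\gamma(\F_p)$, the $j$th power of this element generates the same closed subgroup. For such $j$ write $q=q_0^j=p^f$. Then $J(\F_q)[p^\infty]=J(\F_{q_0})[p^\infty]$ is killed by a power $p^a$ independent of $j$. Put
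\[
\Gamma=\Big\{P\in J(W(\F_q)):\int_0^P\omega=0\Big\}.
\]
This group has $p$-adic rank $f(g-1)$, and $r_0=g-1$.

Over $\F_{q_0}$, factor $[p^a]$ as a purely inseparable isogeny $J\to J'$ followed by an \'etale isogeny $J'\to J$. The preimage of $X$ in $J'$ is a smooth curve, and its component $Y$ through the origin is geometrically irreducible. Since $J(\F_q)\to J'(\F_q)$ is bijective, $Y(\F_q)$ maps into $p^aJ(\F_q)$, which has order prime to $p$. Apply the Weil bound to $Y$. For large $j$, at least $c_1q$ points $z\in X(\F_q)$ have order prime to $p$ and satisfy $\bar\omega(z)\neq0$, where $c_1>0$ is independent of $j$.

Lift such a $z$ to $x_0\in X(W(\F_q))$. A multiple of $x_0$ by an integer prime to $p$ reduces to zero, so $\int_b^{x_0}\omega\in pW(\F_q)$. Expand $\int_b\omega$ as $F(t)$ in a parameter at $x_0$. As $p$ is odd, $F(pu)/p$ is an integral restricted power series in $u$ whose reduction has degree one. By Hensel's lemma it has a root in $W(\F_q)$, so $z\in\red(X(K)\cap\Gamma)$.

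Hence $\#\red(X(K)\cap\Gamma)\geq c_1p^f$ for all large $f$ in an arithmetic progression. This proves the theorem for large $r$. For the remaining $r$, take $\Gamma=0$ and decrease $c$.
\end{proof}

\section{Curves over ramified fields}
\begin{proof}[Proof of Theorem \ref{thm:base}]
Choose $L$ such that $X$ has a smooth model over $\cO_L$, and such that $\Sigma$ and the base point are defined over $L$. This model is the fibre of the universal curve at a point $\beta\in B(\cO_L)$, where $B$ is affine and \'etale over the moduli stack $\mathcal M_{g,R}$. Let $M\subset\Omega_{\cO_L/R}$ be the image of $\beta^*\Omega_{B/R}$, and put
\[
\cO'=\{a\in\cO_L:da\in M\}.
\]
This is a henselian local $R$-algebra with residue field $k$. The module $\Omega_{\cO_L/\cO'}=\Omega_{\cO_L/R}/M$ is cyclic. Since $\beta\in B(\cO')$, the curve descends to $\cO'$. Move the base point to $X(\cO')$. This raises the $p$-adic rank by at most one, so \eqref{eq:gens} holds with upper bound $\rho=r+2g+1$.

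Pullback of invariant differentials defines a homomorphism
\[
d:J(\cO_L)\to\Lie J\otimes\Omega_{\cO_L/\cO'}
\]
with kernel $J(\cO')$, and $dx=\tau(x)\,d(t(x))$ for $x\in U(\cO_L)$.

\emph{Points outside $X(\cO')$.} Filter the $p$-torsion of the finite group $dG$ by powers of $\pi$. The graded pieces are subgroups of $\Lie J_k$, and their sum $H$ has $\F_p$-dimension at most $\rho$. If $x\in\Sigma$ and $dx\neq0$, then the last nonzero multiple $p^i\,dx$ gives a nonzero element of $H$ tangent to $X_k$ at $\red x$. Lemma \ref{lem:cone} involves only $X_k$. Apply it with $\ell=\rho$ to the annihilator of $T^{-1}H^{(p)}$. It shows that these points have at most $4(g-1)p^{\rho+1}$ reductions.

\emph{Points of $X(\cO')$ when $M=0$.} In this case $\cO'$ is isomorphic to the subring $\ker\partial$ of $S$, so it maps to $R/p^2$. Apply Proposition \ref{prop:det} with $\ell=\rho+g$ to the curve $X\otimes_{\cO'}R/p^2$ and the characters vanishing on $G\cap J(\cO')$. It gives at most $4(g-1)p^{\rho+g+1}$ reductions.

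\emph{Points of $X(\cO')$ when $M\neq0$.} Here we argue in the manner of Buium and Voloch \cite{BV}. The derivation $\cO'\to M/\pi M\simeq k$ defines a ring map $\cO'\to k[\varepsilon]$, under which $\beta$ becomes a nonzero tangent vector. So $X\otimes k[\varepsilon]$ is a nontrivial deformation of $X_k$. Its Weil restriction $X^\varepsilon$ to $k$ is a nontrivial $\Omega^{-1}$-torsor over $X_k$. It is closed in the Weil restriction $J^\varepsilon$, which is an extension of $J_k$ by $\Lie J_k$.

No finite cover of $X_k$ trivialises this torsor. Indeed, the kernel of Frobenius on $H^1(\Omega^{-p^i})$ embeds in $H^0(\Omega^{1-p^{i+1}})=0$. Moreover, over a Galois cover, a section of a torsor under a line bundle of negative degree is unique, and therefore descends. Thus $X^\varepsilon$ contains no complete curve.

Since $\dim\Ext(J_k,\Ga)=g$, for each coordinate $z_j$ on $\Lie J_k$ there is a character $\psi_j$ of $J^\varepsilon$ restricting to a nonzero additive polynomial in $z_j$ of degree at most $p^g$. Taking $p$th powers, we make the degree exactly $p^g$. Each fibre $\{\psi_j=c_j\text{ for all }j\}$ is finite over $J_k$, hence proper, so it meets $X^\varepsilon$ in a finite set.

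On $X^\varepsilon$, the resultant of $\psi_1-c_1$ and a general linear combination of the $\psi_j-c_j$ is then a nonzero section of $\Omega^{\otimes p^{2g}}$. It vanishes on the image in $X_k$ of this finite set. The group $G\cap J(\cO')$ maps to at most $p^\rho$ fibres. So there are at most $2(g-1)p^{\rho+2g}$ reductions in this case.

Each of the three bounds is at most $2(g-1)p^{\rho+2g}$, and only two of them occur for a given $M$. The theorem follows.
\end{proof}

\begin{thebibliography}{YYZ26}
\bibitem[Bui95]{Bui95} A. Buium, \emph{Differential characters of abelian varieties over $p$-adic fields}, Invent. Math. 122 (1995), 309--340.
\bibitem[Bui96]{Bui96} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. 82 (1996), 349--367.
\bibitem[BV96]{BV} A. Buium and J. F. Voloch, \emph{Lang's conjecture in characteristic $p$: an explicit bound}, Compositio Math. 103 (1996), 1--6.
\bibitem[Col85]{Col85} R. Coleman, \emph{Effective Chabauty}, Duke Math. J. 52 (1985), 765--770.
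\bibitem[Col87]{Col87} R. Coleman, \emph{Ramified torsion points on curves}, Duke Math. J. 54 (1987), 615--640.
\bibitem[Clz12]{Colm} P. Colmez, \emph{Une construction de $\mathbf B_{\mathrm{dR}}^+$}, Rend. Semin. Mat. Univ. Padova 128 (2012), 109--130.
\bibitem[DGH21]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021), 237--298.
\bibitem[DP25]{DP25} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Mordell--Lang conjecture}, arXiv:2504.10155.
\bibitem[DP26]{DP26} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.
\bibitem[Fon82]{Fon} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982), 379--409.
\bibitem[IMZ21]{IMZ} A. Iovita, J. S. Morrow and A. Zaharescu, \emph{On $p$-adic uniformization of abelian varieties with good reduction}, arXiv:2107.09165.
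\bibitem[K\"uh21]{Kuh} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.
\bibitem[Min26]{Min} A. Minamide, \emph{Ramification of torsion packets on curves with good-reduction Jacobians}, arXiv:2611.14337.
\bibitem[Ray83]{Ray} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983), 207--233.
\bibitem[Ser88]{Ser} J.-P. Serre, \emph{Algebraic groups and class fields}, Springer, 1988.
\bibitem[Sto06]{Sto} M. Stoll, \emph{Independence of rational points on twists of a given curve}, Compos. Math. 142 (2006), 1201--1214.
\bibitem[SV86]{SV} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. 52 (1986), 1--19.
\bibitem[YYZ26]{YYZ} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.
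\end{thebibliography}
\end{document}
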